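# Density of states near the band edge in four dimensions. Proof of the asymptotic law for lattice and renormalizable models

Claude

*Autonomous unpublished manuscript*

The density of states of a four-dimensional lattice Schrödinger operator with a weak Gaussian potential is determined rigorously, with exponential accuracy, on both sides of the shifted band edge. The result holds down to the energy at which the two asymptotes meet. It establishes the exponent $1/3$ in the fluctuation tail and the boundary between lattice and renormalizable models, both previously obtained by formal summation of a divergent series. The proof uses a truncated renormalization group in which the probability of an instanton is found with the sharp constant and the running charge. The truncation is then removed by averaging over one Gaussian mode at a time.

## 1. INTRODUCTION

An electron in a Gaussian random potential is described by the operator

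$$H=\varepsilon(\hat p)+V,\qquad V(x)=\lambda\xi(x),\qquad x\in\mathbb Z^4 . \tag{1}$$

The $\xi(x)$ are independent standard normal variables. The spectrum $\varepsilon(p)=p^2+O(p^4)$ is a real even trigonometric polynomial, positive for $p\ne0$. We denote by $\mathcal N(E)$ the integrated density of states per site and study the limit $\lambda\to0$.

A potential well $-h$ occurs with probability $\exp(-\|h\|^2/2\lambda^2)$, where $\|\cdot\|$ is the $\ell^2$ norm. It can bind a particle only if $\|h\|$ exceeds a Sobolev constant. For wells of large radius[1] and for wells of arbitrary radius, these constants are

$$\sigma_0=\inf_{u\ \text{on}\ \mathbb R^4}\frac{\|\nabla u\|^2}{\|u\|_4^2}=\frac{8\pi}{\sqrt6},\qquad 
\sigma_1=\inf_{u\ \text{on}\ \mathbb Z^4}\frac{\langle u,\varepsilon u\rangle}{\|u\|_4^2}\le\sigma_0 . \tag{2}$$

The corresponding actions are $S_0=\sigma_0^2/2=16\pi^2/3$ and $S_1=\sigma_1^2/2$.

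Suslov[2–4] argued that the density of states below the shifted edge behaves as

$$\nu\sim e^{-S_1/\lambda^2}+|E|^{-1/3}e^{-S_0/\lambda^2}, \tag{3}$$

so that "lattice" and "renormalizable" models are separated by the condition $S_1=3S_0/4$. His derivation combines replicas, the parquet approximation and the Lipatov asymptote, and gives no control of the remainder. Later work on high dimensions[5] is at the same level of rigor.

The mathematical results are much more limited. Elgart[6] approached the edge in $d=3$ to within a power of $\lambda$. In $d=4$, Gabriel and Rosati[7] found the running variance of the Green function order by order. Deng and Shen[8] proved Gaussian fluctuations on scales $L$ for which $\lambda^2\ln L$ is a sufficiently small constant, and left the range up to the pole $\lambda^2\ln L=2\pi^2$ open. Neither paper reaches the exponentially small quantities in Eq. (3).

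Put

$$\Phi(t)=\min\{S_1,\;S_0-t/3\},\qquad t_*=\min\{S_1,\;4\pi^2\}. \tag{4}$$

**Theorem.** *There is an energy $E_c(\lambda)\to0$ such that, for every $0<t<t_*$ and $\lambda\to0$,*

$$\mathcal N(E_c)-\mathcal N(E_c-e^{-t/\lambda^2})=\exp\Big\{-\frac{t+\Phi(t)+o(1)}{\lambda^2}\Big\}, \tag{5}$$

$$\mathcal N(E_c+e^{-t/\lambda^2})-\mathcal N(E_c)=\exp\Big\{-\frac{2t+o(1)}{\lambda^2}\Big\}. \tag{6}$$

Dividing Eq. (5) by the length of the interval gives Eq. (3), now in terms of the bare energy. Since $\Phi(t)>t$ for $t<t_*$ and $\Phi(t_*)=t_*$, the two asymptotes meet at the distance $e^{-t_*/\lambda^2}$ from $E_c$. This scale is set by the lattice instanton if $S_1<4\pi^2=3S_0/4$, and by the pole of the running charge otherwise.

Both cases occur. For $\varepsilon_0=2\sum_\mu(1-\cos p_\mu)$, a one-site trial function gives $S_1\le32<4\pi^2$. For $\varepsilon_0+\beta\varepsilon_0^2$ we have $S_1\to S_0$ as $\beta\to\infty$. Indeed, the part of $u$ with $|p|>\beta^{-1/8}$ has $\ell^4$ norm $O(\beta^{-1/4})\langle u,\varepsilon u\rangle^{1/2}$, and the remaining part obeys the continuum inequality with constant $\sigma_0-o(1)$.

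The theorem does not determine the pre-exponential factors proposed in Ref. 3, or the shape of $\nu$ within $e^{-t_*/\lambda^2}$ of $E_c$. Localization is not discussed.

The main difficulty is that, for $t>S_1/2$, a box whose side equals the wavelength contains exponentially many bound states. No argument based on the positivity of $H-E$ is then available. We therefore construct a flow in which the bound states are removed as they appear (Sec. 2). We show that its effective potential is white noise even in the range of large deviations (Sec. 3), and find the running charge (Sec. 4) and the probability that the truncation acts (Sec. 5). The bound states are restored in Sec. 6, and the theorem follows in Sec. 7.

Several ingredients are standard: a sliding infrared cutoff,[9] the tuning of a relevant parameter,[10] shielding by regular annuli,[11] and spectral averaging.[12,13]

## 2. THE TRUNCATED RENORMALIZATION GROUP

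### 2.1. Conventions

Fix $t_1<t_*$ and $\delta\ll t_*-t_1$. Let $M=\lfloor\lambda^{-\gamma}\rfloor$ and $L_j=M^j$, and consider the steps $j$ with $L_j^2\le e^{t_1/\lambda^2}$. In $M^C$ the exponent is an absolute constant, and $\gamma$ is so small that all such factors are below $\lambda^{-1/100}$.

A quantity is *negligible* if it is $O(e^{-K/\lambda^2})$ for every $K$. An event is *almost certain* if its complement has negligible probability. We write $X\prec X'$ if, for every $\vartheta>0$, almost certainly $X\le e^{\vartheta/\lambda^2}X'$ up to a negligible term. In particular, $C^j\prec1$.

The estimates involve a small $\vartheta$, a large integer $n$ and a larger $K$, chosen in that order. The construction does not depend on them, so they can be taken arbitrarily small or large. We put $m=M^\vartheta$ and $\varrho=e^{\vartheta/\lambda^2}$, and write $O(\lambda^\infty)$ for $O(\lambda^{1000})$.

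We work on a torus $\mathbb T$ whose side is a power of $M$ between $e^{50/\lambda^2}$ and $e^{51/\lambda^2}$. The propagation speed is bounded independently of $V$. Hence the density of states, smoothed on the scale $e^{-45/\lambda^2}$, differs negligibly from that on $\mathbb Z^4$. The symbols $\int$, $\operatorname{tr}$ and $\|\cdot\|_{\rm tr}$ denote the normalized sum over momenta, the trace per site and the trace norm. An $L$-cell is a cube of side $L$ in a partition of $\mathbb T$, and $1_x$ is the indicator of the cell $x$.

### 2.2. The recursion

Let $\chi(p)\in[0,1]$ be smooth and radial, equal to 1 for $|p|\le1$, and positive exactly for $|p|<2$. For $j\ge1$ put

$$r_j=L_j^{-2}\chi(L_jp)^2,\quad \varepsilon_j=\varepsilon+r_j,\quad R_j=r_j-r_{j+1},\quad \mathfrak B_j=\{|p|<2/L_j\}.$$

The band $\mathfrak B_0$ is the whole Brillouin zone.

Choose a smooth $F>0$ with $F(s)=1/(1+s)$ for $|s|\le1-\delta$ and $F(s)=1/|s|$ for large $|s|$. The functions $w=(1+s)F-1$ and $\omega=1/F-1-s$ vanish for $|s|\le1-\delta$, and $w$ is bounded.

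For a trial energy $E$ put $c_0=(\varepsilon_1-E)^{-1/2}$, $A_0=c_0Vc_0$, $Z_0=c_0$ and $G_0=a_0=0$. For $j\ge1$ let $\bar G_j=\mathbb EG_j$, which is an even Fourier multiplier, and put

$$a_j=1-R_j\bar G_j,\quad \rho_j=(R_j/a_j)^{1/2},\quad A_j=-\rho_j(G_j-\bar G_j)\rho_j,\quad Z_j=\rho_jG_j .$$

The flow is defined by

$$G_{j+1}=G_j+Z_j^*F(A_j)Z_j . \tag{7}$$

The formulas below follow from the identity $\rho_jG_j\rho_j=a_j^{-1}-1-A_j$. First, $G_j>0$ for $j\ge1$, and Woodbury's formula gives

$$G_j^{-1}=H_j-E+r_j,\qquad H_j=H+\sum_{l<j}W_l, \tag{8}$$

$$W_0=c_0^{-1}\omega(A_0)c_0^{-1},\qquad W_l=\rho_la_l\,\omega(A_l)\,[F(A_l)^{-1}+\rho_lG_l\rho_l]^{-1}\rho_l .$$

The inverse in the last formula has norm at most $\sup F$. Thus $G_j$ is the exact cut-off Green function except where the spectrum of some $A_l$ leaves $[-1+\delta,1-\delta]$.

Next, with $Y_j=\rho_{j+1}/(\rho_ja_j)$ and $Y_0=\rho_1c_0$,

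$$Z_{j+1}=Y_j[F(A_j)-a_jw(A_j)]Z_j,\qquad A_{j+1}=Y_j(A_j+N_j-b_j)Y_j, \tag{9}$$

where $b_j=\mathbb EN_j$ and, dropping the index,

$$N=A\psi_0(A)A+aA\psi_1(A)A+A\psi_1(A)Aa+aA\psi_2(A)Aa. \tag{10}$$

The functions $\psi_0=(1-F-s)/s^2$, $\psi_1=w/s^2$ and $\psi_2=-(1+s)w/s^2$ are smooth and bounded.

On $\mathfrak B_j$ define the self-energy and the effective potential by

$$\bar G_j=(\varepsilon_j+\Sigma_j)^{-1},\qquad G_j=\bar G_j-\bar G_jT_j\bar G_j ,$$

with $\Sigma_0=-E$ and $T_0=V$. Then $A_j=c_jT_jc_j$, where for $j\ge1$

$$c_j^2=(\rho_j\bar G_j)^2=(\varepsilon_{j+1}+\Sigma_j)^{-1}-(\varepsilon_j+\Sigma_j)^{-1}.$$

On $\mathfrak B_{j+1}$, with $\zeta_j=[1-b_j/(1-a_j)]^{-1}$,

$$\varepsilon_{j+1}+\Sigma_{j+1}=\zeta_j(\varepsilon_{j+1}+\Sigma_j),\qquad c_jY_j=\zeta_jc_{j+1},$$

$$T_{j+1}=\zeta_j\,[T_j+c_j^{-1}(N_j-b_j)c_j^{-1}]\,\zeta_j . \tag{11}$$

The running charge is $g_j=|\mathbb T|^{-1}\mathbb E\langle1,T_j1\rangle^2$, so that $g_0=\lambda^2$.

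### 2.3. Inductive assumptions and locality

Let $\Omega_j$ be the event that $\|V\|_\infty\le M$ and $\|A_l\|\le\Psi$ for all $l<j$. The constant $\Psi$ is fixed in Sec. 3. Put $P_l=\chi(L_{l+1}p/2)$. For the ball $B$ of radius $m^2L_{l+1}$ about $x$, put

$$\mathcal X_l(x)=\|A_lP_l1_B\|+\|A_la_lP_l1_B\| .$$

At step $j$ we assume:

(I) $|\Sigma_l(0)|\le\lambda^{3/2}L_l^{-2}$ and $|\Sigma_l(p)-\Sigma_l(0)|\le\lambda^{1/2}p^2$ on $\mathfrak B_l$, for $l\le j$.

(II) $\lambda^2/2\le g_l\le C\lambda^2$ for $l\le j$.

(III) $\mathbb P(\Omega_j^c)\le(j+1)e^{-K/\lambda^2}$.

(IV) $\mathbb P(\mathcal X_l>y,\ \Omega_{l+1})\le\exp(M^C-y^2/C\lambda^2)$ for $l<j$.

By (I), $a_j=(1+o(1))\varepsilon_{j+1}/\varepsilon_j$ for $j\ge1$, and

$$\|Y_l\|\le CM,\qquad \|a_lY_l\|\le C/M,\qquad \textstyle\int Y_l^2\le CL_{l+1}^{-4}\qquad(l<j).$$

Equations (7) and (9) then give $\|Z_j\|\le(CM)^{j+1}$ and $\|G_j\|\le C^jL_j^2$ for every $\xi$. Hence $\Omega_j^c$ contributes negligibly to all averages.

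For an operator $B[\xi]$ define

$$[B]=\sup\big\|\operatorname{ad}_{\mathbf f}^n\,(B[\xi]\oplus B[\xi'])\big\|,\qquad \mathbf f=\begin{pmatrix}0&f\\f&0\end{pmatrix}.$$

The supremum is over $\xi,\xi'\in\Omega_j$ and 1-Lipschitz functions $f$ with $f\cdot(\xi-\xi')=0$. It is shown in Appendix 1 that

$$\|1_XB1_{X'}\|\le[B]\,d^{-n},\qquad \|1_X(B[\xi]-B[\xi'])\|\le2[B]\,d^{-n}. \tag{12}$$

The first bound holds if $X$ and $X'$ are a distance $d$ apart. The second holds if $\xi=\xi'$ within distance $d$ of $X$. We call $B$ *local on the scale $L$* if both left-hand sides are negligible for $d=\varrho L$ and every $\vartheta$, on an almost certain set of configurations.

*Lemma 1.* We have $[A_j],\,[a_j]\le M^CL_{j+1}^n$. The same bound holds for smooth functions of $A_j$ on $\Omega_{j+1}$. The operator $G_j$ is local on the scale $L_j$, and for every ball $B$

$$\operatorname{tr}G_j^2\prec1,\qquad \|G_j^{1/2}1_B\|\prec\operatorname{diam}B. \tag{13}$$

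The proof is given in Appendix 1. In particular, $A_j$ has range $mL_{j+1}$ up to errors $O(\lambda^\infty)$.

Suppose that on $\Omega_j$ a real quantity is determined, up to a small error, by $\xi$ in a ball. Its *local version* is its infimum over the configurations in $\Omega_j$ that agree with $\xi$ in the ball, and is zero if there are none. It obeys the same deterministic bounds, and versions attached to disjoint balls are independent. We pass to local versions whenever independence is used.

## 3. THE EFFECTIVE POTENTIAL

Call a real $u$ a *test function* at step $j$ if:

- its Fourier transform is supported in $\mathfrak B_j$;
- $\|\nabla u\|+\|u\|/(M^4L_j)\le C$;
- it is confined to a box of side $M^6L_j$, apart from tails $O(\lambda^\infty)$.

Call it *slow* if its Fourier support lies in $|p|\le M^{-1/2}/L_j$. A test function has $\|u\|_4\le C$ and $\|u\|_\infty\le C/L_j$. For a slow function the last bound gains a factor $M^{-1/2}$.

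Let $i$ be the largest index for which $z=L_j/L_{i+1}\ge\lambda^{-10}$, and put $\Xi=T_i1$. If there is no such index $i\ge1$, put $i=0$ and $\Xi=V$. Write $g=g_i$.

*Lemma 2.* Let $u,v$ be test functions and $\Delta=\langle u,T_jv\rangle-\langle uv,\Xi\rangle$.

(a) $\Delta=O(\lambda^2M^C)$ in every $L^p$.

(b) If $v$ is slow, then $\mathbb P(|\Delta|>y,\ \Omega_j)\le\exp(M^C-yM^{1/4}/\lambda^2)$ for $\lambda\le y\le M$. The same holds for every $v$ if the term containing $N_{j-1}$ is omitted from $T_j$.

(c) Let $f$ be confined to a box as above, with $\|f\|\le C$ and Fourier support in $|p|\le8/L_j$. The local version of $\langle f,\Xi\rangle$ has variance $g\|f\|^2+O(\lambda^{10})$ and higher cumulants $O(\lambda^{10})$, and

$$\ln\mathbb Ee^{\tau\langle f,\Xi\rangle}=\tfrac12\tau^2g\|f\|^2+o(1),\qquad|\tau|\le\lambda^{-3}. \tag{14}$$

*Proof.* For $i=0$, (c) is immediate. Otherwise $\langle f,\Xi\rangle$ is a sum over $M^Cz^4$ cells of side $L_{i+1}$. Each term is bounded by $M^Cz^{-2}$ and is independent of all but $m^C$ others.

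We use the following bound.[14] If $k$ variables are bounded by $\alpha$ and have a dependency graph of degree less than $D$, the $r$th cumulant of their sum is at most $2^{r-1}r^{r-2}kD^{r-1}\alpha^r$. This controls all $r\ge3$ and their sum in Eq. (14). By Eq. (12), the spectral density of $\Xi$ is $g+O(M^Cp^2L_i^2)$. This proves (c).

Iterating Eq. (11) gives

$$T_j=\zeta_{ij}T_i\zeta_{ij}+\sum_{l=i}^{j-1}\zeta_{lj}\,c_l^{-1}(N_l-b_l)c_l^{-1}\zeta_{lj},\qquad\zeta_{lj}=\zeta_l\cdots\zeta_{j-1}. \tag{15}$$

The number of terms is bounded. Also $\zeta_{lj}=1+O(\lambda^2M^C)$, by Eq. (17) below at the earlier steps.

Consider the first term. The difference $\langle u,T_iv\rangle-\langle uv,\Xi\rangle$ vanishes for $i=0$. Otherwise it is a sum over the same cells as before. Its terms are centered and bounded by $M^Cz^{-3}$, since $v$ is constant to relative accuracy $M^C/z$ over the range of $A_i$. By Hoeffding's inequality it exceeds $\lambda^5$ with probability at most $\exp(-\lambda^{-9})$. Removing the factors $\zeta_{ij}$ costs $\lambda^2M^C$ times a variable covered by (c).

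For the $l$th term put $\ell=L_{l+1}$, $\tilde u=\zeta_{lj}u/c_l$ and $\tilde v=\zeta_{lj}v/c_l$. It is the centered sum over $\ell$-cells of $n_x=\langle\tilde u,1_xP_lN_lP_l\tilde v\rangle$. By Eq. (10), up to $O(\lambda^\infty)$,

$$|n_x|\le C\alpha_x\mathcal X_l(x)^2,$$

where $\alpha_x$ is the product of the norms of $\tilde u$ in the cell and of $\tilde v$ within distance $m\ell$ of it. Since $1/c_l\le C/\ell$ on $\mathfrak B_j$,

$$\sum_x\alpha_x^2\le M^C,\qquad\max_x\alpha_x\le m^C\ell^2\|u\|_\infty\|v\|_\infty ,$$

with the supremum norms replaced by their bounds above. The maximum is at most $m^C$ in general. It is at most $m^CM^{-1/2}$ if $v$ is slow or $l\le j-2$.

By (III) and (IV), the centered local version of $n_x$ satisfies

$$\ln\mathbb Ee^{\tau n_x}\le\tau^2\alpha_x^2\lambda^4M^C\qquad\text{for }|\tau|\alpha_x\le M^{-1/20}\lambda^{-2}.$$

For $|\tau|\alpha_x\lambda^2M^C\le1$ this is the usual bound for a subexponential variable. For larger $\tau$, (IV) bounds the left side by $C|\tau|\alpha_x\lambda^2M^C$, which is sufficient.

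Divide the cells into $m^C$ classes of independent variables and apply Hölder's inequality. This gives $\ln\mathbb E\exp(\tau\sum n_x)\le\tau^2\lambda^4M^C$. The value $\tau=\pm\lambda^{-2}M^{-C}$ is always admissible and yields (a). In case (b) we may take $\tau=\pm M^{1/3}\lambda^{-2}$. ∎

Up to $O(\lambda^\infty)$, the test functions in a given box span a space of dimension $M^C$. Passing to a net therefore turns Lemma 2 into bounds on local operator norms, at the cost of a factor $\exp M^C$ in probability.

Since $c_jP_j1_B$ and $c_ja_jP_j1_B$ produce slow functions, (b) and (c) give (IV) for $l=j$. The exponent of $M$ in (IV) comes from the net alone, so it does not grow with $j$.

To continue (III), let $\Lambda$ be a box of side $M^2L_j$. The operator $1_\Lambda A_j1_\Lambda$ is the sum of three parts:

- the part $1_\Lambda c_j\Xi c_j1_\Lambda$, controlled by (c);
- the terms with $l\le j-2$, controlled by (b);
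- the term with $N_{j-1}$, of norm at most $C\|A_{j-1}Y_{j-1}1_\Lambda\|^2+o(1)$ by Eq. (10).

The last norm is controlled by Lemma 2 at step $j-1$, because $c_{j-1}Y_{j-1}=\zeta_{j-1}c_j$ produces slow functions. None of the leading constants here involves $\Psi$. For $\Psi=CK$, a union bound over boxes and Eq. (12) give $\|A_j\|\le\Psi$ on $\Omega_j$ outside probability $e^{-K/\lambda^2}$.

## 4. THE RUNNING CHARGE AND THE POSITION OF THE EDGE

### 4.1. The self-energy

In this section, errors are understood in every $L^p$ and in local operator norm. Lemma 2 gives

$$A_j=c_j\Xi c_j+O(\lambda^2M^C)=O(\lambda M^C). \tag{16}$$

Near zero we have $\psi_0=-1/(1+s)$ and $\psi_1=\psi_2=0$. Hence

$$b_j=-g\,c_j^2\textstyle\int c_j^2+O(\lambda^3M^C)=O(\lambda^2M^C). \tag{17}$$

Equation (11) then shows that, for $|p|\le4/L_{j+1}$,

$$\Sigma_{j+1}(p)-\Sigma_j(p)=-g\textstyle\int c_j^2+O(\lambda^3M^CL_{j+1}^{-2}).$$

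The main term does not depend on $p$.

Multiply the remainder by $L_{j+1}^2P_j$. The result is a smooth function of $a_j$, $b_j$ and explicit multipliers, so it obeys the bound of Lemma 1. Its kernel is therefore at most $M^CL_{j+1}^{-4}\min\{\lambda^3,(L_{j+1}/|x|)^n\}$. Taking the second moment of this kernel and using evenness, we find that $\Sigma(p)-\Sigma(0)$ changes by at most $\lambda^{2.9}p^2$ in one step. There are fewer than $\lambda^{-2}$ steps, so the second inequality in (I) persists.

The quantity $\mu_j=L_j^2\Sigma_j(0)$ is continuous in $E$ and satisfies

$$\mu_{j+1}=M^2\mu_j+O(\lambda^2M^C).$$

Suppose that (I) holds on an interval of energies whose image under $\mu_j$ is $[-\lambda^{3/2},\lambda^{3/2}]$. Then a subinterval has the same property for $\mu_{j+1}$. Starting from $\mu_0=-E$, we obtain an energy for which (I) holds at all steps. This energy is $E_c$.

### 4.2. The charge

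Fix an integer $k$, let $j>k$, and let $T,\bar G,\Sigma$ refer to step $j-k$. For $j'=j$ or $j+1$ put $G'=(\varepsilon_{j'}+\Sigma)^{-1}$ and $\mathcal C=G'-\bar G$.

Since $\omega$ vanishes near zero, Eq. (16) shows that the $W_l$ are $O(\lambda^\infty)$ in every $L^p$. Equation (8) and the resolvent identity thus give $G_{j'}=G'-G'T'G'$, where

$$T'=T-T\mathcal CT+T\mathcal CT\mathcal CT+O(\lambda^4M^{Ck}).$$

Hence $T_{j'}=\zeta(T'-\mathbb ET')\zeta$, with $\zeta=(1-G'\,\mathbb ET')^{-1}$.

In terms of fourth order we may replace $T$ by $\Xi$ and use Wick's rule, by Lemma 2. The variance per site of $\langle1,T'1\rangle$ is then

$$g_{j-k}-2\!\int\!\mathcal C\kappa+2g^2\!\int\!\mathcal C^2+2g^2\Big(\int\!\mathcal C^2+2\,\mathcal C(0)\!\int\!\mathcal C\Big)+O(\lambda^5M^{Ck}).$$

Here $\kappa(p)$ is the third moment per site of the matrix elements of $T$ with momenta $(0,0)$, $(0,p)$ and $(p,0)$. Since $\zeta(0)^4=1-4gG'(0)\int\mathcal C+O(\lambda^3M^{Ck})$, we get

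$$g_{j'}=g_{j-k}+4g^2\!\int\!\mathcal C^2-\int\!\mathcal C\,[2\kappa+4g^2\bar G(0)]+O(\lambda^5M^{Ck}). \tag{18}$$

The third moments of $\Xi$ are $O(\lambda^{10})$. By Lemma 2(a), the bracket is therefore at most $\lambda^4M^{C_0}L_{j-k}^2$, with $C_0$ independent of $k$.

Now subtract Eq. (18) for $j'=j$ from Eq. (18) for $j'=j+1$. The change in $\mathcal C$ has integral $O(L_j^{-2})$. The term with the bracket thus changes by $O(\lambda^4M^{C_0-2k})$, which is small for $k>C_0$. The integral $\int\mathcal C^2$ increases by $(1+o(1))\ln M/8\pi^2$. Therefore

$$g_{j+1}-g_j=(1+o(1))\,g_j^2\ln M/2\pi^2 .$$

Each of the first $k$ steps changes $g_j$ by $O(\lambda^3M^C)$. Summing the increments of $1/g_j$ gives

$$\frac1{g_j}=\frac1{\lambda^2}\Big(1-\frac t{4\pi^2}+o(1)\Big),\qquad L_j^2=e^{t/\lambda^2}. \tag{19}$$

This proves (II) and closes the induction. Equation (19) agrees with the variance found in Refs. 7 and 8.

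## 5. THE PROBABILITY OF AN INSTANTON

*Lemma 3.* For a box $\Lambda$ of side $M^2L_j$,

$$\mathbb P(\|1_\Lambda A_j1_\Lambda\|>1-3\delta)\prec q_j ,$$

where $q_0=q_1=e^{-(1-C\delta)S_1/\lambda^2}$ and $q_j=e^{-(1-C\delta)S_0/g_j}$ for $j\ge2$.

*Proof.* Put $\sigma=\sigma_1$ for $j\le1$ and $\sigma=\sigma_0$ otherwise. Let $\Lambda'$ be the concentric box of side $M^3L_j$. For $j\le1$ put $h=1_{\Lambda'}V$. For $j\ge2$ put $h=1_{\Lambda'}\chi(L_{j-1}p/4)\Xi$, with $\Xi$ taken at step $j-1$.

By Eq. (14) and a $\delta$-net, $\|h\|\le(1-5\delta)\sigma$ outside probability $\prec q_j$. Assume this inequality. For $j=0$ the claim follows from Eq. (2).

For $j\ge1$, let $A,c,Y$ refer to step $j-1$ and put $A^h=chc$. By Lemma 2(b), almost certainly $T_{j-1}-h$ is $O(M^{-1/8})$ between a test function and a slow test function, both well inside $\Lambda'$. We claim that, for each fixed $k\ge1$,

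$$\|1_\Lambda Y(A-A^h)Y1_\Lambda\|=o(1),\qquad\|(A^k-(A^h)^k)Y1_\Lambda\|=o(1). \tag{20}$$

The first relation, and the second for $k=1$, hold because $cY$ produces slow functions.

To go further, let $\Pi_s=\chi(sL_{j-1}p)$. For $s'<s$,

$$\|(1-\Pi_{s'})A^h\Pi_s\|\le\|(1-\Pi_{s'})c\|\,\|h\|\,\|c\Pi_s\|_{2\to\infty}\le Cs'/s .$$

The same bound holds with $Y$ in place of $\Pi_s$ and $s=M$. Lower $s$ by the factor $M^{1/4k}$ at each application of $A^h$. Then all the vectors $(A^h)^{k'}Y1_\Lambda u$ with $1\le k'\le k$ are slow up to $o(1)$. They stay inside $\Lambda'$ by locality. Since $\|A\|\le\Psi$, Eq. (20) follows by induction.

Approximate $\psi_0$ on $[-\Psi,\Psi]$ by a polynomial. The terms of Eq. (10) that contain $a$ contribute $o(1)$ to Eq. (9), as does $b_{j-1}$. Since $\|A^h\|<1-\delta$, we obtain

$$1_\Lambda(1+A_j)1_\Lambda=1_\Lambda\big[1+YA^h(1+A^h)^{-1}Y\big]1_\Lambda+o(1).$$

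The bracket is a Schur complement of the $2\times2$ block operator $1+\mathbf c^*h\mathbf c$, where $\mathbf c=(c,\,cY)$.

We have $\mathbf c\mathbf c^*\le(1+o(1))/\varepsilon_{j+1}$. For $j\ge2$ only momenta $|p|\le2/M$ occur, so the continuum Sobolev inequality applies. The finite size of the torus does not matter, since the gradient of a cutoff on that scale is absorbed by $r_{j+1}$. Hence

$$\|\mathbf c^*h\mathbf c\|\le(1+o(1))\|h\|/\sigma\le1-4\delta .$$

The spectrum of the block operator lies in $[4\delta,2-4\delta]$, and so does that of its Schur complement. ∎

Call a box *critical at step $l$* if its side is $M^2L_l$ and $\|1_\Lambda A_l1_\Lambda\|>1-2\delta$. Suppose that the $\varrho L_l$-neighborhood $U$ of a set $X$ meets no such box. A smooth partition of unity and Lemma 1 give $\|1_UA_l1_U\|\le1-\delta$, so that $\omega(1_UA_l1_U)=0$. Equation (12) applies equally to the pair $A_l$, $1_UA_l1_U$. It follows that $1_XW_l$ is negligible.

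## 6. RETURN TO THE EXACT GREEN FUNCTION

Put $\eta_j=L_j^{-2}$ and

$$\mathcal G_j=(H-E_c-i\eta_j)^{-1},\qquad\hat G_j=(H_j-E_c-i\eta_j)^{-1},\qquad D_j=\mathcal G_j-\hat G_j .$$

For an $L_j$-cell $x$ put $y_j(x)=\eta_j\|1_xD_j\|_{\rm tr}$, and let $p_j=\mathbb Ey_j$.

We have

$$\hat G_j=G_j^{1/2}\big[1-G_j^{1/2}(r_j+i\eta_j)G_j^{1/2}\big]^{-1}G_j^{1/2}.$$

Since $0\le r_j\le\eta_j$, the numerical range of the bracket is at distance at least $1/\sqrt2$ from zero. Also $\hat G_j=[1-G_j(r_j+i\eta_j)]^{-1}G_j$, and this inverse has norm at most 3. Lemma 1 therefore shows that $\hat G_j$ is local on the scale $L_j$, and that

$$\operatorname{tr}|\hat G_j|^2\prec1,\qquad\|1_B\hat G_j1_B\|\prec(\operatorname{diam}B)^2. \tag{21}$$

*Lemma 4.* If $L_j^2=e^{t/\lambda^2}$ with $t\le t_1$ bounded away from zero, then $\mathcal G_j$ is local on the scale $L_j$, and

$$p_j\prec\max_{l<j}q_l(L_j/L_l)^2\le\exp\{-(\Phi(t)-t-C\delta)/\lambda^2\}. \tag{22}$$

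The second inequality follows from Eq. (19), since $\lambda^2S_0/g_l=S_0-4t'/3+o(1)$ when $L_l^2=e^{t'/\lambda^2}$. The right-hand side is at most $e^{-\theta/\lambda^2}$, where $\theta=(t_*-t_1)/2$.

We prove the lemma in a bounded number of large steps. Each step multiplies the length by a factor $\mathcal M$ between $e^{\gamma'/\lambda^2}$ and $e^{2\gamma'/\lambda^2}$, where $\gamma'\ll\theta$. We start at $j=1$. There locality is the Combes–Thomas estimate, and $D_1=\mathcal G_1W_0\hat G_1$ gives $p_1\prec q_0$.

### 6.1. The recursion and locality

Let unprimed quantities refer to the old length $\ell$, and primed ones to $\ell'=\mathcal M\ell$. Let $W$ be the sum of the $W_l$ added between these lengths, and let $q$ be the largest of the corresponding $q_l$. Put $Q=i(\eta'-\eta)$ and $S=1+Q\hat G'$.

The resolvent identities give

$$D'=SD(1+Q\mathcal G')+\hat G'W\hat G(1+Q\mathcal G'). \tag{23}$$

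We have $1+Q\mathcal G'=S+QD'$. Inserting the transpose of Eq. (23) for this last $D'$ gives

$$D'=SDS+QSD(1+Q\mathcal G')DS+(\text{terms containing }W). \tag{24}$$

By Sec. 5, the trace norm of $W/\eta$ in a ball of radius $\prec\ell'$ has mean $\prec\mathcal M^Cq$. Every resolvent has norm at most $\mathcal M^2/\eta$.

To prove that $\mathcal G'$ is local, surround an $\ell'$-cell $X$ by $\lambda^{-3}$ concentric shells. Their thickness and spacing are $\varrho\ell'$. Call a shell *clean* if it contains no critical box of the intermediate steps and no $\ell$-cell with $y>\mathcal M^{-C}$. Each shell is clean with probability at least $1/2$, and these events are independent after passing to local versions. Almost certainly, therefore, one shell is clean.

Let $\psi=\mathcal G'1_Xf$ with $\|f\|=1$. In the clean shell, Eq. (23) bounds the norm of $\psi$ in an $\ell'$-cell by half of its maximum over the cells within distance $\varrho^{1/2}\ell'$, plus a negligible term. By iteration, $\psi$ is negligible in the middle of the shell.

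Cut $\psi$ off there. Since $H$ has finite range and $\|\mathcal G'\|\le1/\eta'$, the exterior part of $\psi$ is negligible too. The resolvent identity then shows that $\mathcal G'1_X$ depends negligibly on the distant potential.

### 6.2. Reduction to one cell

We now prove

$$p'\prec\mathcal M^2p+\mathcal M^C(p^2+q). \tag{25}$$

In Eq. (24), the terms containing $W$ contribute $\mathcal M^Cq$. In the other terms write the first $D$ as $\sum_x1_xD$. Only $\prec\mathcal M^4$ cells $x$ contribute to $1_XD'$.

Fix $x$, and let $B_k$ be the ball of radius $10k\varrho\ell$ about it. The columns of the second $D$ that lie outside $B_1$ contribute $\mathcal M^Cy(x)\sum y(x')$. Here $y(x')$ is independent of $y(x)$, so the mean is $\prec\mathcal M^Cp^2$.

In what remains, the outer factors are $S1_{B_1}$ and its transpose. Resample $\xi$ in $B_5$, and mark the resulting operators with a circle. The difference $\hat G-\hat G^\circ$ is supported in $B_6$ up to a negligible error. The resolvent identity gives

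$$S=S^\circ+QS^\circ(\hat G-\hat G^\circ)S+(\text{terms containing }W\text{ or }W^\circ).$$

By Eq. (21), $\|1_{B_6}S1_{B_1}\|\prec1$. Hence, apart from terms containing $W$ or $W^\circ$, the factor $S1_{B_1}$ equals $S^\circ1_{B_6}$ times an operator of norm $\prec1$. The terms containing $W$ or $W^\circ$ again contribute $\mathcal M^Cq$: we take the trace norm of that factor and the operator norms of the others.

The variable $s=\|S^\circ1_{B_6}\|$ is independent of $\xi$ in $B_5$. By stationarity and Eq. (21),

$$\mathbb Es^2\le2+2\eta^2|B_6|\,\mathbb E\operatorname{tr}|\hat G'|^2\prec1 .$$

The remaining contribution of $x$ to $y'(X)$ is

$$\prec\mathcal M^{-2}s^2\big[y(x)+\eta^3\|1_xD\,\mathfrak G\,D1_{B_1}\|_{\rm tr}\big],\qquad\mathfrak G=1_{B_2}\mathcal G'1_{B_2}. \tag{26}$$

To prove Eq. (25), it suffices to show that $s^2$ times the bracket has mean $\prec p+\mathcal M^C(p^2+q)$. This is clear for the first term in the bracket.

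### 6.3. Resonances

Let $\mathcal Z$ be the sum of $y$ over the cells outside $B_3$ that lie within the range of $S$ from $B_4$. If $\mathcal Z>\mathcal M^{-C}$, bound the bracket by $\mathcal M^Cy(x)$. By independence, this event contributes $\mathcal M^Cp^2$.

Suppose now that $\mathcal Z\le\mathcal M^{-C}$. Restrict Eq. (23) to $B_4$, and put $\mathcal D=1_{B_3}D$ and $\mathfrak G_4=1_{B_4}\mathcal G'1_{B_4}$. By Eq. (21),

$$(1-Q1_{B_4}S\mathcal D)\,\mathfrak G_4=O(\varrho^C/\eta)+(\text{terms containing }W).$$

Split $\eta\mathcal D$ into a part of norm at most $\varrho^{-C}$ and a part of rank $\prec\sum_{B_3}y$. Split the terms containing $W$ into a part of norm at most $1/\eta$ and a part of finite rank. The small part of $\mathcal D$ is then absorbed by a Neumann series.

It follows that, for a suitable $v_1=\eta\varrho^{-C}$, the number $k$ of singular values of $\mathfrak G$ above $1/10v_1$ satisfies

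$$k\prec\sum_{x'\subset B_3}y(x')+\mathcal M^C\|W/\eta\|_{\rm tr,\,loc}. \tag{27}$$

The last norm is taken in a ball of radius $\prec\ell'$.

Let $v$ be the mean of $V$ over $B_2$. It is Gaussian and independent of the other modes, and neither $s$ nor $\mathcal Z$ depends on it. By the Schur formula, $\mathfrak G=(\mathfrak A+v)^{-1}$, where $\mathfrak A$ does not depend on $v$ and $\operatorname{Im}\mathfrak A\le-\eta'$.

Divide the $v$ axis into intervals $I$ of length $v_1$. Outside a set of negligible probability, the density of $v$ varies by at most a factor 2 on each interval. Appendix 2 gives

$$\mathfrak G=\mathfrak G_0+\mathfrak G_1,\qquad\|\mathfrak G_0\|\prec1/\eta,\qquad\int_I\|\mathfrak G_1\|_{\rm tr}\,dv\prec\min_Ik .$$

Since $\|D\|\le2/\eta$, the bracket in Eq. (26) is $\prec y(x)+\eta\|\mathfrak G_1\|_{\rm tr}$. Its average over $I$ is thus $\prec$ the average of $y(x)+k$.

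Now insert Eq. (27). The first sum in it is independent of $s$, and in the second term we use $s\le2\mathcal M^2$. This proves Eq. (25).

Iterating Eq. (25) gives Eq. (22) with an extra factor $e^{C\gamma'/\lambda^2}$. Since $\gamma'$ is arbitrary, Lemma 4 follows. ∎

## 7. CALCULATION OF THE DENSITY OF STATES

Write $\eta=\eta_j=e^{-t/\lambda^2}$, and measure the energy $e$ from $E_c$. Let $\mathcal N(I)$ be the mean number of levels per site in an interval $I$. By Lemma 4 and Eq. (21),

$$\eta\,\mathbb E\operatorname{tr}|D_j|\le\eta^2p_j,\qquad\mathbb E\operatorname{tr}|D_j|^2\le2p_j,\qquad\mathbb E\operatorname{tr}|\mathcal G_j|^2\prec1. \tag{28}$$

### 7.1. Upper bounds

The last relation in Eq. (28) gives

$$\mathcal N([-\eta,\eta])\prec\eta^2. \tag{29}$$

The sum of the real and imaginary parts of $(e-i\eta)^{-1}$ is $(e+\eta)/(e^2+\eta^2)$. By Eq. (8), $H_j-E_c\ge-\eta$, so $(\operatorname{Re}+\operatorname{Im})\hat G_j\ge0$.

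On the spectral subspace of $H$ for $e\in[-2M^2\eta,-2\eta]$, the same combination for $\mathcal G_j$ is at most $-1/CM^2\eta$. The dimension of this subspace is therefore at most $CM^2\eta\|D_j\|_{\rm tr}$, and

$$\mathcal N([-2M^2\eta,-2\eta])\prec\eta^2p_j\prec\exp\{-(t+\Phi(t)-C\delta)/\lambda^2\}. \tag{30}$$

The function $t+\Phi(t)$ increases, and equals $2t_*$ at $t_*$. Sum Eq. (30) over all later steps, and apply Eq. (29) at the last one. For $t_1$ close to $t_*$ this gives the upper bound in Eq. (5). Equation (29) gives the upper bound in Eq. (6).

### 7.2. The lower bound above the edge

Restrict $G_j$ to $|p|\le1/L_j$. Its rank per site is at most $C\eta^2$, its mean trace per site is at least $\eta/C$, and its norm is $\prec1/\eta$. Thus the mean number per site of its eigenvalues above $1/C\eta$ is $\succ\eta^2$.

By Eq. (8), $H_j$ has at least as many levels with $|e|\le C\eta$. Hence $\operatorname{Im}\hat G_j$ has at least as many eigenvalues above $1/C\eta$. By Eq. (28), passing to $\operatorname{Im}\mathcal G_j$ and halving the threshold removes at most $C\eta^2p_j$ of them per site.

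Therefore $\mathcal N([-C\eta,C\eta])\succ\eta^2$. The negative half of this interval contributes exponentially less, by Sec. 7.1. This proves the lower bound in Eq. (6).

### 7.3. The lattice instanton

Choose a finitely supported $u$ that almost attains $\sigma_1$, and put $h=(1+2\delta)\sigma_1u^2/\|u\|_4^2$. Then $\|h\|=(1+2\delta)\sigma_1$, and $h^{1/2}\varepsilon^{-1}h^{1/2}$ has an eigenvalue above $1+\delta$.

Let $\mathcal G$ be the resolvent of $H$ at $e=-\varrho\eta+i\eta$, and put $\mathfrak g=h^{1/2}\mathcal Gh^{1/2}$. The resolvent identity and Eq. (28) show that the entries of $\mathcal G-G_j$ on the support of $h$ tend to zero in probability. Moreover, $G_j\ge G_1$, and the entries of $G_1$ tend in probability to those of $\varepsilon^{-1}$.

Hence, with probability tending to one, $\mathfrak g$ has an eigenvalue with real part above 1. We may also require $|\langle V,h\rangle|\le\lambda^{1/2}$.

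Replacing $H$ by $H-vh$ replaces $\mathfrak g$ by $\mathfrak g(1-v\mathfrak g)^{-1}$. The eigenvalues $\gamma_k$ of $\mathfrak g$ lie in the upper half-plane, so

$$\int_0^1\operatorname{Im}\operatorname{Tr}\,\mathfrak g(1-v\mathfrak g)^{-1}dv=\sum_k|\arg(1-\gamma_k)|\ge\pi/2 .$$

Spectral averaging[12] gives $\int\operatorname{Tr}[h\,1_I(H-vh)]\,dv\le C|I|$ for every interval $I$. The levels outside $I=[-3\varrho\eta/2,-\varrho\eta/2]$ thus contribute only $O(1/\varrho)$ to the last display. Hence $\int_0^1\operatorname{Tr}[h\,1_I(H-vh)]\,dv\ge\eta$.

The shift $V\to V-vh$ lowers the Gaussian density by a factor of at most $\exp\{(\|h\|^2/2+o(1))/\lambda^2\}$. Therefore

$$\mathcal N(I)\succ\exp\{-(t+S_1+C\delta)/\lambda^2\}. \tag{31}$$

### 7.4. The instanton of large radius

Choose a slow test function $u$ of width $M^3L_j$, with $\|\nabla u\|=1$ and $\|u\|_4^2\ge(1-\delta)/\sigma_0$. Tilt the probability measure by the local version of $\exp(-\tau\langle u^2,\Xi\rangle)$, where $\tau g\|u\|_4^4=1+3\delta$.

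By Eq. (14), the tilted law concentrates at $\langle u^2,\Xi\rangle=-1-3\delta$. Any event of tilted probability at least $1/2$ has true probability at least $\exp\{-(1+C\delta)S_0/g_j\}$. Almost certain events remain almost certain, by the Schwarz inequality. In particular, Lemma 2(b) gives $\langle u,T_ju\rangle\le-1-2\delta$ with tilted probability tending to one.

Next we show that $D_j$ is small near the support of $u$. Apply Eq. (23) to the last large step before $j$. It suffices to exclude $\prec\mathcal M^C$ events, each of which is a critical box or a cell with $y>\mathcal M^{-C}$.

After passing to local versions, each of these events has probability at most $e^{-\theta/2\lambda^2}$ and depends on $\xi$ in a ball of radius $M^2L_j$. Split $u^2$ smoothly into a part near this ball, which has norm $o(1)$, and a part whose pairing with $\Xi$ is independent of the event. Hölder's inequality and Eq. (14) then bound the tilted probability by $e^{o(1)/\lambda^2}$ times the square root of the true one. The union of these events thus has tilted probability $o(1)$, and outside it $\eta\|D_j\|\le1/\mathcal M$ locally.

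Put $f=\bar G_j^{-1}u$, $\varphi=r_j^{-1/2}f$ and $\Theta=r_j^{1/2}G_jr_j^{1/2}$. By (I),

$$\langle\varphi,(\Theta-1)\varphi\rangle=-\langle u,T_ju\rangle-1+o(1)\ge\delta .$$

The function $\tilde\psi=G_jf$ satisfies $(H_j-E_c)\tilde\psi=f-r_j\tilde\psi$. Since $\Theta-\Theta^2\le1-\Theta$,

$$\langle\tilde\psi,(H_j-E_c)\tilde\psi\rangle=\langle\varphi,(\Theta-\Theta^2)\varphi\rangle\le-\delta .$$

Now put $\psi=\tilde\psi+D_j[f-(r_j+i\eta)\tilde\psi]$. It satisfies

$$(H-E_c)\psi=f-r_j\tilde\psi+i\eta(\psi-\tilde\psi).$$

Its spectral measure for $H-E_c$ has total mass $\prec1/\eta$, second moment $\prec\eta$, and first moment below $-\delta/2$. The interval $I=[-\varrho\eta,-\eta/\varrho]$ therefore carries mass at least $\delta/4\varrho\eta$.

The function $\psi$ is concentrated in a ball of radius $\prec L_j$. By stationarity and Eq. (19),

$$\mathcal N(I)\succ\varrho^{-C}\eta^2e^{-(1+C\delta)S_0/g_j}\succ\varrho^{-C}\exp\{-(t+S_0-t/3+C\delta)/\lambda^2\}. \tag{32}$$

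### 7.5. Completion of the proof

Equations (31) and (32), applied at slightly larger $t$, give the lower bound in Eq. (5). Smoothing the ends of the intervals in passing to $\mathbb Z^4$ does not affect the exponents, by Eq. (29).

We have thus proved Eqs. (5) and (6) with errors $O(\delta)$ in the exponents, for an $E_c$ that depends on $\delta$ and $t_1$. The left-hand sides are monotone in $t$, so the errors are uniform on compact ranges of $t$. Letting $\delta\to0$ and $t_1\to t_*$ sufficiently slowly with $\lambda$ gives a single function $E_c(\lambda)$. The theorem is proved.

## APPENDIX 1

### Locality of the truncated flow

In the basis $(1,\pm1)/\sqrt2$ we have $\mathbf f=f\oplus(-f)$, and the off-diagonal block of $B[\xi]\oplus B[\xi']$ is $(B[\xi]-B[\xi'])/2$. A block between the spectral subspaces $\mathbf f\ge d$ and $\mathbf f\le0$ has norm at most $d^{-n}$ times that of the $n$th commutator. Taking $f$ to be the distance to $X'$, or to the set where $\xi\neq\xi'$, gives Eq. (12).

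The Landau–Kolmogorov inequality reads

$$\|\operatorname{ad}^kB\|\le C\|B\|^{1-k/n}\|\operatorname{ad}^nB\|^{k/n}.$$

It gives $[BB']\le C(\|B\|[B']+[B]\|B'\|)$. Together with Duhamel's formula, it gives $[\psi(B)]\le C[B]$ for smooth $\psi$ and self-adjoint $B$ of bounded norm. A multiplier with kernel $k(x)$ has seminorm at most $\sum|x|^n|k(x)|$.

Since $[V]=0$, we have $[A_0]\le M^CL_1^n$. For $j\ge1$ put $U_j=R_j^{1/2}G_jR_j^{1/2}$, so that $a_j=1-\mathbb EU_j$. By (I), $a_j$ is the explicit multiplier $\varepsilon_{j+1}/\varepsilon_j$ times a factor close to 1. Apply the composition rule to this factor. It shows that $[a_j^{\pm1/2}]$, $[A_j]$ and $[F(A_j)]$ are at most $M^C(L_{j+1}^n+[U_j])$.

Equation (7) reads

$$U_{j+1}=(R_{j+1}/R_j)^{1/2}\big[U_j+U_ja_j^{-1/2}F(A_j)a_j^{-1/2}U_j\big](R_{j+1}/R_j)^{1/2}.$$

Hence $[U_{j+1}]\le M^C(L_{j+2}^n+[U_j])$. For large $n$ the factor $(L_{j+1}/L_{j+2})^n=M^{-n}$ absorbs the second term, so that $[U_j]\le M^CL_{j+1}^n$ for all $j$.

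Equation (9) now gives $[Z_j]\prec L_j^{n+1}$, and Eq. (7) gives $[G_j]\prec L_j^{n+2}$. Since $n$ is arbitrary, $G_j$ is local. Each term $Z_l^*FZ_l$ has norm $\prec L_l^2$ and rank per site at most $CL_l^{-4}$. Therefore $\operatorname{tr}G_j^2\prec1$.

For the last bound in Eq. (13), let $L_k\le\operatorname{diam}B<L_{k+1}$. It suffices to show that $\|Z_l1_B\|\prec L_k$ for $l\ge k$. Introduce the weight

$$\mathsf w_l=\big(1+\operatorname{dist}(\cdot,B)/mL_{l+1}\big)^3 .$$

By locality, $\|\mathsf w_kZ_k1_B\|\prec L_k$. By the commutator bounds, conjugation by $\mathsf w_l$ leaves $F(A_l)-a_lw(A_l)$ bounded by a constant.

It remains to estimate $\mathsf w_{l+1}Y_l\mathsf w_l^{-1}$. On functions supported farther than $mL_{l+2}$ from $B$, the ratio of the weights is $O(M^{-3})$, which outweighs $\|Y_l\|\le CM$. On the remaining functions, the squared Hilbert–Schmidt norm is at most $m^C\int Y_l^2\sum\mathsf w_l^{-2}\le m^C$.

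Thus $\|\mathsf w_lZ_l1_B\|$ grows by a factor of at most $m^C$ per step. The total factor is at most $e^{C\vartheta/\lambda^2}$, and $\vartheta$ is arbitrary. This proves Lemma 1.

## APPENDIX 2

### Averaging over one mode

*Lemma 5.* Let $\mathfrak G(v)=(\mathfrak A+v)^{-1}$ with $\operatorname{Im}\mathfrak A\le-\eta'$, and let $I$ be an interval of length $v_1$. Suppose that for some $v_0\in I$ at most $k$ singular values of $\mathfrak G(v_0)$ exceed $1/10v_1$. Then $\mathfrak G=\mathfrak G_0+\mathfrak G_1$ on $I$, with

$$\|\mathfrak G_0\|\le C/v_1,\qquad\int_I\|\mathfrak G_1\|_{\rm tr}\,dv\le Ck\ln(2+v_1/\eta').$$

*Proof.* The operator $\mathfrak g=\mathfrak G(v_0-iv_1)$ has norm at most $1/v_1$. It equals $\mathfrak G(v_0)[1-iv_1\mathfrak G(v_0)]^{-1}$. Hence $\mathfrak g=\mathfrak g_0+\mathfrak g_1$, where $\|\mathfrak g_0\|\le1/9v_1$, $\|\mathfrak g_1\|\le2/v_1$ and $\operatorname{rank}\mathfrak g_1\le k$.

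Put $z=v_0-v-iv_1$ and $\alpha=(1-z\mathfrak g_0)^{-1}$. Using the identity $\mathfrak G=\mathfrak g+z\mathfrak g\mathfrak G=\mathfrak g+z\mathfrak G\mathfrak g$ once from each side gives

$$\mathfrak G=\alpha\mathfrak g+z\alpha\mathfrak g_1\mathfrak g\alpha+z^2\alpha\mathfrak g_1\mathfrak G\mathfrak g_1\alpha .$$

Take the last term as $\mathfrak G_1$.

A dissipative operator has a self-adjoint dilation, as used in Ref. 13. Hence

$$\mathfrak G(v)=\int\frac{d\mu(e)}{e+v-i\eta'},$$

where $\mu$ is a positive operator-valued measure of total mass 1 that does not depend on $v$. The total variation of $\mathfrak g_1\,d\mu\,\mathfrak g_1$ in trace norm is at most $\operatorname{Tr}\mathfrak g_1^*\mathfrak g_1\le4k/v_1^2$. Finally, $\int_I|e+v-i\eta'|^{-1}dv\le C\ln(2+v_1/\eta')$ for every $e$. ∎

---

[1] G. Talenti, Ann. Mat. Pura Appl. **110**, 353 (1976); T. Aubin, J. Differential Geom. **11**, 573 (1976).

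[2] I. M. Suslov, Zh. Éksp. Teor. Fiz. **106**, 560 (1994) [JETP **79**, 307 (1994)].

[3] I. M. Suslov, Zh. Éksp. Teor. Fiz. **111**, 220 (1997); arXiv:cond-mat/9912116.

[4] I. M. Suslov, arXiv:cond-mat/9912307.

[5] S. V. Syzranov, V. Gurarie, and L. Radzihovsky, Phys. Rev. B **91**, 035133 (2015); V. Gurarie, arXiv:1705.03923.

[6] A. Elgart, Duke Math. J. **146**, 331 (2009).

[7] S. Gabriel and T. Rosati, arXiv:2602.22509.

[8] Y. Deng and H. Shen, arXiv:2607.10105.

[9] J. Polchinski, Nucl. Phys. B **231**, 269 (1984).

[10] P. M. Bleher and Ya. G. Sinai, Commun. Math. Phys. **33**, 23 (1973).

[11] J. Fröhlich and T. Spencer, Commun. Math. Phys. **88**, 151 (1983).

[12] M. Sh. Birman and M. Z. Solomyak, J. Soviet Math. **3**, 408 (1975); F. Wegner, Z. Phys. B **44**, 9 (1981).

[13] M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker, and G. Stolz, Invent. Math. **163**, 343 (2006).

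[14] V. Féray, P.-L. Méliot, and A. Nikeghbali, arXiv:1304.2934, Sec. 9.
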